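# Wall crossing and the moduli spaces of K3 surfaces

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

Donaldson [D2] proposed to regard the Seiberg-Witten invariants of families as cohomology classes on the classifying space of the diffeomorphism group. Li and Liu [LL] developed this theory, described its chambers by a period bundle, and proved a wall crossing formula. One of their motivating examples was the hyperkähler family of K3 surfaces. Kronheimer [K] applied the same equations to families of symplectic forms.

For the K3 surface there are classical moduli spaces with which these classifying spaces can be compared. One would like to know how much of their topology survives when only the symplectic structure, or only the smooth structure, is remembered. We prove that all of their rational homology survives. We also prove that, rationally, wall crossing accounts for every restriction on the monodromy of a smooth or symplectic family.

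Let $X$ be the smooth manifold underlying a K3 surface, and let $\Lambda=H^2(X;\mathbf Z)$. A *root* is a class $\delta\in\Lambda$ with $\delta\cdot\delta=-2$. The group $\mathrm{Diff}(X)$ acts on $\Lambda$ through the group $O^+$ of isometries preserving the orientation of positive three-planes [D1].

Let $T$ be the space of positive three-planes in $\Lambda\otimes\mathbf R$ which are orthogonal to no root. By the Torelli theorem and Yau's theorem, $T$ carries the universal family of marked Ricci-flat K3 surfaces, taken up to scale, and $O^+$ acts on this family ([Be], [GKT]). Let $\omega$ be a Kähler form on $X$ with class $a$, not necessarily rational. The planes in $T$ containing $a$ form the connected space $T_a$ of marked Kähler K3 surfaces with class $a$ ([BR], [Sm]). The stabilizer $O^+_a$ of $a$ acts on it.

For subgroups $\Gamma\subset O_a^+$ and $\Gamma\subset O^+$ respectively, put
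$$M_{a,\Gamma}=T_a\times_\Gamma E\Gamma,\qquad M_\Gamma=T\times_\Gamma E\Gamma .$$
Let $\mathrm{Mod}_\Gamma(X,\omega)\subset\pi_0\mathrm{Symp}(X,\omega)$ and $\mathrm{Diff}_\Gamma(X)\subset \mathrm{Diff}(X)$ be the subgroups whose action on $\Lambda$ lies in $\Gamma$. The universal families, together with Moser's theorem, give maps
$$M_{a,\Gamma}\longrightarrow K(\mathrm{Mod}_\Gamma(X,\omega),1),\qquad M_\Gamma\longrightarrow B\mathrm{Diff}_\Gamma(X).$$

**Theorem 1.1.** *For every Kähler form $\omega$ on $X$ and every subgroup $\Gamma\subset O_a^+$, the map*
$$H_*(M_{a,\Gamma};\mathbf Q)\longrightarrow H_*(\mathrm{Mod}_\Gamma(X,\omega);\mathbf Q)$$
*is injective in all degrees. Its source and target have the same image in $H_*(\Gamma;\mathbf Q)$.*

When $a$ is a primitive integral class and $\Gamma=O_a^+$, the space $M_{a,\Gamma}$ is the homotopy type of the moduli stack of polarized K3 surfaces of degree $a^2$. So every rational cohomology class of that moduli space comes from the symplectic mapping class group.

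**Theorem 1.2.** *For every subgroup $\Gamma\subset O^+$, the map*
$$H_*(M_\Gamma;\mathbf Q)\longrightarrow H_*(B\mathrm{Diff}_\Gamma(X);\mathbf Q)$$
*is injective in all degrees. Its source and target have the same image in $H_*(\Gamma;\mathbf Q)$.*

The assertions about images have a geometric form.

**Theorem 1.3.** *Given a smooth K3 bundle over a closed connected oriented manifold $B$, there are a closed oriented manifold $B'$, a map $B'\to B$ of nonzero degree, and a family of Ricci-flat K3 surfaces over $B'$ whose local system $H^2$ is the pull-back of the given one. If the given bundle is a symplectic bundle with fibre $(X,\omega)$, the new family can be taken to be a family of Kähler K3 surfaces with class $a$.*

The restriction on the monodromy is a real one. It has the following counterpart for other four-manifolds.

**Theorem 1.4.** *Let $Y$ be a closed simply connected smooth four-manifold with $|\sigma(Y)|>8$ and $p=\min(b^+,b^-)\ge2$. The automorphism group of its intersection form contains a subgroup $A\cong\mathbf Z^p$ such that no injective homomorphism $\mathbf Z^p\to A$ is the monodromy of a smooth $Y$-bundle over the $p$-torus.*

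Let us compare these results with earlier work. Seidel [Se] found nontrivial squared Dehn twists, and Sheridan and Smith [SS] showed by mirror symmetry that symplectic Torelli groups of K3 surfaces can be infinitely generated. Smirnov [Sm] used Kronheimer's method to detect the loops around the walls of $T_a$, which is the degree one case of the injectivity in Theorem 1.1 for trivial $\Gamma$. Baraglia [B1] detected the two-spheres around the walls of $T$ in the same way. For trivial $\Gamma$, injectivity in higher degrees can be deduced by multiplying their classes. Giansiracusa, Kupers and Tshishiku [GKT] compared $M_\Gamma$ with $B\Gamma$ in low degrees, and so obtained nonzero characteristic classes of K3 bundles.

It is expected that the polarized moduli space is aspherical (compare [A]) and that its fundamental group is a retract of the symplectic mapping class group. Theorem 1.1 establishes the consequence of this expectation for rational homology, without mirror symmetry. The analogue of Theorem 1.4 for $p=1$ goes back to Friedman and Morgan [FM]. For finite subgroups see [FL] and [LS].

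For general $\Gamma$, the cohomology of the moduli space mixes the cohomology of $\Gamma$ with that of the stabilizers of all intersections of walls. The obvious way to extend these classes would use the Orlik-Solomon relations among the classes linking the walls. We do not know that the Seiberg-Witten classes satisfy these relations. We avoid them by building a cochain model of the moduli space from the monomials with no broken circuit. Its differential never uses a relation, and passing to level three makes it equivariant. The only input from gauge theory is then that each single wall is a boundary.

We do not prove injectivity on homotopy groups, and we do not address the equality of family Seiberg-Witten and Gromov invariants conjectured in [LL]. The smooth Torelli group of $X$ is nontrivial by [KPT], so $M_\Gamma\to B\mathrm{Diff}_\Gamma(X)$ is not a homotopy equivalence.

In §2 we derive the consequence of wall crossing that we need. In §3 we construct the cochain model. In §4 we prove the four theorems.

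## §2. Family Seiberg-Witten invariants

### §2.1. The equations and the period vector

Let $Y$ be a closed oriented simply connected four-manifold with $p=b^+\ge2$. A metric determines the space $H^+\subset H^2(Y;\mathbf R)$ of self-dual harmonic classes. Write $v^+$ for the projection of a class $v$ to $H^+$, and $|v^+|^2=v^+\cdot v^+$.

For a Spin$^c$ structure with determinant line $L$ and a self-dual two-form $\mu$, the Seiberg-Witten equations are
$$D_A\psi=0,\qquad F_A^+=q(\psi)+i\mu ,\tag{2.1}$$
where $q$ is the usual quadratic map. Let $h(\mu)$ be the harmonic part of $\mu$. The *period vector* is
$$w=2\pi c_1(L)^++h(\mu)\in H^+ .$$
Reducible solutions exist exactly when $w=0$. A "solution" may be reducible or irreducible.

We use two standard consequences of the a priori estimates. First, the set of parameters admitting no solution is open. Second, over a compact set of parameters $\|F_A^+\|_{L^2}$ is bounded independently of the Spin$^c$ structure. Hence there is a constant $C$ such that
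$$|c_1(L)^+|\le C\quad\text{whenever a solution exists.}\tag{2.2}$$

### §2.2. Counting the points on a wall

Assume that $c_1(L)^2=\sigma(Y)+8$. The Dirac operator then has complex index one, and the moduli space has expected dimension $1-p$.

Consider a $Y$-bundle over a closed oriented manifold $B$ of dimension $p-1$, with a fibrewise Spin$^c$ structure of this kind and an orientation of $H^+$. For a family of parameters with $w$ nowhere zero, the signed count of solutions after a small generic perturbation is an integer $SW$. This is the critical case of [LL].

**Proposition 2.1** ([LL], Proposition 4.5 and Theorem 4.10; see also [BK]). *Along a path of such families of parameters, $SW$ changes by the signed number of zeros of $w$ on $B\times[0,1]$, up to a sign which depends only on the orientation conventions.*

**Lemma 2.2.** *Let $Q$ be a compact connected oriented $p$-manifold with nonempty boundary. Consider a $Y$-bundle over $Q$ with a Spin$^c$ structure as above, an orientation of $H^+$, and a family of parameters. If there are no solutions over $\partial Q$, then the relative Euler number $e(H^+,w|_{\partial Q})$ is zero.*

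*Proof.* Since $H^p(Q;\mathbf Z)=0$, the bundle $H^+$ has a nowhere zero section. We can therefore choose a generic family of perturbations $\mu'$ whose period vector $w'$ vanishes nowhere on $Q$. Its moduli space over $Q$ is a compact oriented one-manifold, so $SW(\partial Q,\mu')=0$. Also $SW(\partial Q,\mu)=0$, because there are no solutions.

The signed number of zeros of the period vector along a path from $\mu$ to $\mu'$ over $\partial Q$ is $\pm e(H^+,w|_{\partial Q})$. By Proposition 2.1 it vanishes. ∎

If $p=3$, it suffices in this lemma that the Spin$^c$ structure on the fibre be invariant under the monodromy. The obstruction to extending it over the family lies in $H^3(Q;\mathbf Z)=0$ (see [B2]).

### §2.3. Smooth and symplectic K3 families

For a root $\delta$, let $\mathfrak s_\delta$ be the Spin$^c$ structure on $X$ with $c_1(L)=2\delta$. We have $(2\delta)^2=-8=\sigma(X)+8$, so §2.2 applies.

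For a smooth family we use $\mu=0$. Then $w=4\pi\delta^+$.

For a symplectic family with fibre $(X,\omega)$ we consider only roots with $\delta\cdot a=0$. Choose compatible almost complex structures $J$, and let $A_0$ be the canonical connection on $K^{-1}$. Fix a smooth function $\chi$ on $\mathbf R$ with $\chi(r)=\mathrm{sign}(r)$ for $|r|\ge1$. Put
$$i\mu_r=\chi(r)F_{A_0}^+-\frac{ir}4\,\omega,\qquad r\in\mathbf R .\tag{2.3}$$
Since $c_1(K)=0$, the period vector is
$$w=4\pi\delta^+-\frac r4\,a,\qquad \delta^+\perp a.\tag{2.4}$$

**Lemma 2.3.**

*(a) For a compact symplectic family there is an $R$, independent of $\delta$, such that there are no solutions for $\mathfrak s_\delta$ and $\mu_r$ when $|r|\ge R$.*

*(b) For a Ricci-flat metric with $\delta^+\ne0$, there are no solutions with $\mu=0$. If the metric is Kähler with class $a$, and $\delta\cdot a=0$, there are no solutions with $\mu=\mu_r$ for any $r$.*

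*Proof.* Part (a) is Taubes's vanishing theorem [T]. We recall its proof to exhibit the uniformity.

Let $r\ge1$. Write $\psi=(\alpha,\beta)$, where $\alpha$ is a section of a line bundle with Chern class $\delta$ and connection $b$. The equations read
$$\bar\partial_b\alpha+\bar\partial_b^*\beta=0,\qquad F_b^{0,2}=\tfrac14\bar\alpha\beta,\qquad i\Lambda_\omega F_b=\tfrac14\,(r+|\beta|^2-|\alpha|^2).$$
Apply $\bar\partial_b$ to the first equation and pair with $\beta$. Use $2\bar\partial_b^*\bar\partial_b=d_b^*d_b-i\Lambda_\omega F_b$, and use $\int i\Lambda_\omega F_b=0$, which holds because $\delta\cdot a=0$. The result is
$$\int_X |d_b\alpha|^2+\tfrac14\big((|\alpha|^2-r)^2+r|\beta|^2+|\alpha|^2|\beta|^2\big)\le C\int_X|d_b\alpha|\,|\beta| .$$
Here $C$ depends only on the supremum of the Nijenhuis tensor. For $r>C^2$ the inequality forces $|\alpha|^2\equiv r$. Then the line bundle is trivial, contrary to $\delta\ne0$.

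For negative $r$, the form (2.3) is the perturbation just considered for the almost Kähler structure $(-\omega,-J)$, with parameter $-r$. The same argument applies.

For (b), the Weitzenböck formula with zero scalar curvature gives
$$\int_X|\nabla_A\psi|^2+c\,\langle F_A^+,F_A^+-i\mu\rangle=0$$
for a constant $c>0$. In the Kähler case $F_{A_0}=0$, and $\int\langle F_A^+,i\omega\rangle$ is a multiple of $\delta\cdot a=0$. In both cases we get $F_A^+=0$, and hence $\delta^+=0$. ∎

## §3. The period bundle and its walls

We treat two cases together.

* **The smooth case.** Here $p=3$, $V=\Lambda\otimes\mathbf R$, $G=O^+$, and $\Delta$ is the set of all roots.
* **The symplectic case.** Here $p=2$, $V=a^\perp$, $G=O_a^+$, and $\Delta$ is the set of roots in $V$.

Let $\mathcal D$ be the space of positive $p$-planes in $V$. Its tautological bundle $\mathcal H$ has a $G$-invariant orientation, metric and connection. Each $\delta\in\Delta$ defines a section $\delta^+$ of $\mathcal H$, whose zero set is the *wall* $H_\delta$. The complement of the walls is $T$ in the smooth case and $T_a$ in the symplectic case. In this section we call it $T$ in both cases.

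### §3.1. Ordering the walls

For $P\in\mathcal D$, the expression $2|v^+|^2-v\cdot v$ is a positive definite quadratic form on $V$. Therefore, for each constant $C$,
$$\text{the sets }\{|\delta^+|\le C\}\subset\mathcal D,\ \delta\in\Delta,\ \text{form a locally finite family.}\tag{3.1}$$

Fix an orthogonal splitting $V=P_0\oplus N_0$ with $P_0\in\mathcal D$. Taking graphs identifies $\mathcal D$ with the convex open set of linear maps $u:P_0\to N_0$ of norm less than one. The wall $H_\delta$ is the zero set of the affine map
$$f_\delta:\mathcal D\to P_0^*,\qquad f_\delta(u)(x)=\delta\cdot(x+ux),$$
and $f_\delta$ depends linearly on $\delta$. For $S\subset\Delta$, the intersection $H_S=\bigcap_{\delta\in S}H_\delta$ is nonempty exactly when the span of $S$ is negative definite. In that case its codimension is $p\cdot\dim\mathrm{span}(S)$.

Choose one element from each pair $\pm x$ of nonzero elements of $\Lambda/3\Lambda$, and order the chosen elements. Let $\Delta^+\subset\Delta$ be the set of roots whose residue is a chosen element. It contains exactly one of $\pm\delta$ for each $\delta$.

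Suppose that distinct $\delta,\eta\in\Delta^+$ span a negative definite space. Then $(\delta-\eta)^2\in\{-2,-4,-6\}$, so $\delta-\eta\notin3\Lambda$. Thus the residues totally order the elements of $\Delta^+$ in any negative definite subspace. Both $\Delta^+$ and these orders are invariant under the subgroup $G(3)\subset G$ acting trivially on $\Lambda/3\Lambda$.

**Definition 3.1.** A finite set $S\subset\Delta^+$ is *admissible* if $H_S\neq\emptyset$ and no $\eta\in\Delta^+$ is a linear combination of elements of $S$ which all come after $\eta$.

These are the sets with no broken circuit, in the language of [OT]. An admissible set is linearly independent, so it has at most $19$ elements. Every subset of an admissible set is admissible, including the empty set. Products indexed by an admissible set will be taken in increasing order.

### §3.2. The homology of the complement

Fix $\epsilon>0$. Multiply the invariant angular form of $\mathcal H$ by a radial cutoff which equals one near the zero section and is supported in $\{|v|<\epsilon\}$. The differential of this $(p-1)$-form extends smoothly across the zero section and is, up to sign, a Thom form [BT].

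Pulling back by $\delta^+$, we get a $(p-1)$-form $\beta_\delta$ on $\mathcal D-H_\delta$ and a closed $p$-form $\tau_\delta$ on $\mathcal D$, with
$$d\beta_\delta=\tau_\delta\quad\text{on }\mathcal D-H_\delta .$$
These families are $G$-equivariant. By (3.1), their supports are locally finite.

Let $\lambda_\delta$ be the primitive of $\tau_\delta$ given by the radial homotopy of the convex set $\mathcal D$. The family $\lambda_\delta$ is again locally finite, though not equivariant. The closed form
$$x_\delta=\beta_\delta-\lambda_\delta$$
has integral $\pm1$ over a sphere linking $H_\delta$. Put $x_S=\prod_{\delta\in S}x_\delta$.

The next lemma is the Orlik-Solomon basis theorem in our setting. The proof is the usual deletion and restriction argument [OT].

**Lemma 3.2.** *Integration of the forms $x_S$ gives an isomorphism*
$$H_*(T;\mathbf R)\longrightarrow\bigoplus_{S\ \mathrm{admissible}}\mathbf R .$$

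*Proof.* We first consider a finite situation. Let $K$ be an open convex subset of an affine space. Take a finite ordered list of pairwise non-proportional nonzero vectors $\delta$ in a vector space, and affine maps $f_\delta:K\to\mathbf R^p$ depending linearly on $\delta$. Assume that every nonempty intersection $H_S$ of their zero sets has codimension $p\cdot\dim\mathrm{span}(S)$. Let $x_\delta$ be the pull-back under $f_\delta$ of the generator of $H^{p-1}(\mathbf R^p-0)$.

We claim that the admissible monomials $x_S$ form a basis of the cohomology of $U=K-\bigcup H_\delta$. We use induction on the length of the list. The claim is clear for the empty list, and vectors with empty zero set can be discarded.

Let $\delta$ be the last vector. Let $U'$ be the complement for the list with $\delta$ deleted, and let $U''=U'\cap H_\delta$. Then $U''$ is the complement for a shorter list on $H_\delta$. This list consists of the other vectors modulo $\delta$, where we keep only the first from each class of proportional ones. Vectors in the same class give the same $x_\eta|_{U''}$ up to sign.

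In the Gysin sequence
$$\cdots\to H^k(U')\to H^k(U)\xrightarrow{\ \mathrm{res}\ }H^{k-p+1}(U'')\to\cdots$$
we have $\mathrm{res}(y\,x_\delta)=\pm y|_{U''}$ for $y\in H^*(U')$. By induction $H^*(U'')$ is spanned by monomials, so $\mathrm{res}$ is onto and the sequence is short exact.

Since $\delta$ is last, a set not containing $\delta$ is admissible exactly when it is admissible for the deleted list. A set $S\cup\{\delta\}$ is admissible exactly when $S$ consists of retained vectors and is admissible for the restricted list. The claim follows.

The claim also shows that $x_S=0$ in cohomology if $H_S=\emptyset$. Indeed, the complement for the list $S$ alone then has no cohomology in degree $(p-1)|S|$.

Now exhaust $\mathcal D$ by relatively compact open convex sets $K$. Only finitely many walls meet $K$. Order them in any way extending the order of the residues. A wall whose root lies in the span of $S$ contains $H_S$. So the admissible sets for $K$ are precisely the admissible sets of Definition 3.1 with $H_S\cap K\ne\emptyset$.

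Integration of the $x_S$ thus identifies $H_*(T\cap K)$ with the sum over these $S$, and the remaining integrals vanish. Take the direct limit. ∎

### §3.3. Virtual sections

Let $W$ be a compact connected manifold, possibly with boundary, with fundamental group $\pi$ and universal cover $\widetilde W$. Suppose we are given a homomorphism $\pi\to G(3)$ and a smooth equivariant map
$$\Pi:\widetilde W\to\mathcal D,\qquad \Pi(\partial\widetilde W)\subset T .$$
Form the bundle
$$\mathrm{pr}:E=\widetilde W\times_\pi T\longrightarrow W .$$
The map $\Pi$ defines a section $s$ of $E$ over $\partial W$.

By (3.1) and compactness, we can choose $\epsilon$ so that $|\delta^+|>\epsilon$ on $\Pi(\partial\widetilde W)$ for all $\delta$.

For $\delta\in\Delta^+$, let $\pi_\delta$ be its stabilizer in $\pi$, and put $W_\delta=\widetilde W/\pi_\delta$. For each $C$,
$$\text{the set }\{|\delta^+\circ\Pi|\le C\}\subset W_\delta\text{ is compact.}\tag{3.2}$$
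Moreover, this set is empty for all but finitely many $\pi$-orbits of roots. Both statements follow by applying (3.1) over a compact set whose translates cover $\widetilde W$. In particular $\Pi^*\tau_\delta$ defines a class
$$o_\delta\in H^p_c(W_\delta,\partial W_\delta;\mathbf R).$$

The following proposition says that if these classes vanish, then $s$ extends over $W$ as far as cohomology can tell.

**Proposition 3.3.** *Suppose that $o_\delta=0$ for all $\delta\in\Delta^+$. Then there is a degree-preserving linear map $\kappa:H^*(E;\mathbf R)\to H^*(W;\mathbf R)$ such that*
$$\kappa\circ\mathrm{pr}^*=\mathrm{id},\qquad \kappa(c)|_{\partial W}=s^*c\quad\text{for all }c.$$

*Proof.* For one root $\delta$ in each $\pi$-orbit, choose a compactly supported primitive of $\Pi^*\tau_\delta$ on $W_\delta$ which vanishes near the boundary. Choose zero if $\Pi^*\tau_\delta=0$. Lift these forms to $\widetilde W$ and translate them. This gives an equivariant, locally finite family of $(p-1)$-forms $\vartheta_\delta$, vanishing on the boundary, with
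$$d\vartheta_\delta=\Pi^*\tau_\delta .$$

Introduce graded commuting symbols $\theta_\delta$ of degree $p-1$, and let
$$\mathcal C=\prod_{S\ \mathrm{admissible}}\Omega^*(\widetilde W\times\mathcal D)\,\theta_S .$$
Define a differential by the Leibniz rule and $d\theta_\delta=\tau_\delta$. It preserves $\mathcal C$ because subsets of admissible sets are admissible, and because the family $\tau_\delta$ is locally finite. Its square is zero because the $\tau_\delta$ are closed. The group $\pi$ acts on the complex $\mathcal C$, since it preserves $\Delta^+$, the orders, and the family $\tau_\delta$.

There are two equivariant cochain maps
$$\begin{aligned}
e_1&:\mathcal C\to\Omega^*(\widetilde W\times T), & e_1\Big(\sum c_S\theta_S\Big)&=\sum c_S\wedge\beta_S,\\
e_2&:\mathcal C\to\Omega^*(\widetilde W), & e_2\Big(\sum c_S\theta_S\Big)&=\sum (\mathrm{id},\Pi)^*c_S\wedge\vartheta_S .
\end{aligned}$$
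Here $\beta_S$ and $\vartheta_S$ are the products over $S$. All the sums are locally finite.

We show that $e_1$ is a quasi-isomorphism. For this purpose we may forget the group action. Put $\theta'_\delta=\theta_\delta-\lambda_\delta$. Since the $\lambda_\delta$ are locally finite and admissibility passes to subsets, this substitution is invertible and gives
$$\mathcal C=\prod_S\Omega^*(\widetilde W\times\mathcal D)\,\theta'_S,\qquad d\theta'_S=0,\qquad e_1(\theta'_S)=x_S .$$
As $\mathcal D$ is contractible, $H^*(\mathcal C)=\prod_SH^*(\widetilde W)\,\theta'_S$. By Lemma 3.2 and the Künneth theorem in homology, $e_1$ maps this product isomorphically onto
$$\mathrm{Hom}\big(H_*(\widetilde W)\otimes H_*(T),\mathbf R\big)=H^*(\widetilde W\times T).$$

Both complexes are bounded. Their terms are equivariant modules over $C^\infty(\widetilde W)$ in which locally finite sums are defined. The group $\pi$ acts freely and properly on $\widetilde W$, so there is a compactly supported function whose translates form a partition of unity. Averaging with it shows that all these terms have vanishing higher $\pi$-cohomology. The mapping cone of $e_1$ is therefore a bounded exact complex of acyclic modules, and it remains exact after taking invariants. Hence
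$$e_1:H^*(\mathcal C^\pi)\longrightarrow H^*(E;\mathbf R)$$
is an isomorphism. Define $\kappa=e_2\circ e_1^{-1}$.

A closed form on $W$ defines an invariant cocycle in $\mathcal C$ having only the component $S=\emptyset$. This shows that $\kappa\circ\mathrm{pr}^*=\mathrm{id}$.

Over $\partial W$, all the forms $\vartheta_\delta$ and $\Pi^*\beta_\delta$ vanish. So for $c=\sum c_S\theta_S$, both $e_2(c)$ and $s^*e_1(c)$ restrict there to $(\mathrm{id},\Pi)^*c_\emptyset$. This proves the second identity. ∎

Dually, we obtain the following.

**Corollary 3.4.** *Under the same hypothesis, $\mathrm{pr}_*:H_*(E;\mathbf Q)\to H_*(W;\mathbf Q)$ is surjective. If $W$ is oriented, then $s_*[\partial W]=0$ in $H_*(E;\mathbf Q)$.*

*Proof.* The map $\mathrm{pr}^*$ is injective. Every class $s^*c$ extends over $W$, and so evaluates to zero on $[\partial W]$. ∎

## §4. The moduli spaces

### §4.1. Wall crossing kills the obstructions

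Keep $W$ and $\pi\to G(3)$ as in §3.3. Let $W_0\subset W$ be a compact submanifold of codimension zero containing a collar of $\partial W$. Assume that $W$ is obtained from $W_0$ by attaching handles of index greater than $p$. We allow $W_0=W$.

Suppose that over $W_0$ there is a K3 bundle with the given monodromy, equipped as follows.

* In the smooth case it has a fibrewise metric, which is Ricci-flat over $\partial W$.
* In the symplectic case it has fibre $(X,\omega)$ and a compatible fibrewise metric, which is Ricci-flat Kähler over $\partial W$.

Over $W_0$, let $\Pi$ be the period map: it is $H^+$ in the smooth case, and $H^+\cap a^\perp$ in the symplectic case. Extend it equivariantly over $\widetilde W$, which is possible since $\mathcal D$ is contractible.

**Proposition 4.1.** *In this situation $o_\delta=0$ for all $\delta\in\Delta^+$.*

*Proof.* Let $Z\subset W_\delta$ be the preimage of $W_0$. The pair $(W_\delta,Z)$ is built from a locally finite family of handles of index greater than $p$. Hence restriction
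$$H^p_c(W_\delta,\partial W_\delta)\longrightarrow H^p_c(Z,\partial W_\delta)$$
is injective. It suffices to work on $Z$.

Let $O\subset Z$ be the set of points at which $|\delta^+|>\epsilon$ and the equations for $\mathfrak s_\delta$ have no solution. In the smooth case this refers to $\mu=0$. In the symplectic case it refers to all $\mu_r$ with $|r|\le R$, where $R$ is given by Lemma 2.3(a) for the compact family over $W_0$.

The set $O$ is open, and it contains $\partial W_\delta$ by Lemma 2.3(b). By (2.2), applied over $W_0$, the function $|\delta^+|$ is bounded on $Z-O$. So $Z-O$ is compact, by (3.2).

The form $\Pi^*\tau_\delta$ vanishes on $O$. We claim that its class in $H^p(Z,O;\mathbf R)$ is zero. Rationally, $H_p(Z,O)$ is generated by smooth maps $(P,\partial P)\to(Z,O)$ from compact connected oriented $p$-manifolds. The integral of $\Pi^*\tau_\delta$ over $P$ is, up to sign, the relative Euler number
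$$e_P=e(\Pi^*\mathcal H,\delta^+|_{\partial P}).$$
We show that $e_P=0$.

In the smooth case, if $P$ is closed then $e_P$ is the Euler number of an oriented bundle of rank three, and is zero. If $P$ has boundary, apply Lemma 2.2 with $Q=P$ and $\mu=0$.

In the symplectic case, take $Q=P\times[-R,R]$ with the perturbations $\mu_r$. There are no solutions over $P\times\{\pm R\}$ by Lemma 2.3(a), and none over $\partial P\times[-R,R]$ by the definition of $O$. We have $H^+=\Pi^*\mathcal H\oplus\mathbf Ra$. By (2.4), the relative Euler number of $w$ is $\pm e_P$. Lemma 2.2 again gives $e_P=0$. This proves the claim.

Thus $\Pi^*\tau_\delta=d\vartheta$ on $Z$, where $\vartheta|_O=d\nu$ for a form $\nu$ on $O$. Choose a smooth function $\rho$ supported in $O$ which equals one near $\partial W_\delta$ and outside a compact set. Then $\vartheta-d(\rho\nu)$ is a compactly supported primitive of $\Pi^*\tau_\delta$ which vanishes near $\partial W_\delta$. ∎

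### §4.2. Proofs of Theorems 1.1, 1.2 and 1.3

Write $M\to\mathcal B$ for either of the maps
$$M_{a,\Gamma}\to K(\mathrm{Mod}_\Gamma(X,\omega),1),\qquad M_\Gamma\to B\mathrm{Diff}_\Gamma(X).$$

Let $W$ be a compact connected oriented manifold with a map to $\mathcal B$, and suppose that a lift $\partial W\to M$ is given. We claim that, after replacing $W$ by a finite cover, Corollary 3.4 applies.

Pass to a finite cover on which the monodromy is trivial modulo three. The lift gives a family of Ricci-flat K3 surfaces over $\partial W$, Kähler in the symplectic case.

In the smooth case, the map to $\mathcal B$ extends this family to a smooth bundle over $W$. Take $W_0=W$ and extend the metrics.

In the symplectic case, take a handle decomposition of $W$ relative to $\partial W$. Let $W_0$ be the union of a collar and the handles of index at most two. The homotopy fibre of
$$B\mathrm{Symp}(X,\omega)\longrightarrow K(\pi_0\mathrm{Symp}(X,\omega),1)$$
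is the classifying space of the identity component, which is simply connected. So the Kähler family over $\partial W$ extends to a symplectic bundle over $W_0$ with the prescribed monodromy. Extend the compatible almost complex structures.

In both cases Proposition 4.1 applies, and hence so does Corollary 3.4. There is also a natural map $E\to M$ covering $W\to B\Gamma$. Its composite with $s$ is homotopic to the given map $\partial W\to M$.

*Injectivity.* Rational homology agrees with rational framed bordism. Let $z\in H_k(M;\mathbf Q)$ map to zero in $H_k(\mathcal B;\mathbf Q)$. A nonzero multiple of $z$ is then represented by a closed framed manifold $B\to M$ which bounds a compact manifold $W\to\mathcal B$.

Apply Corollary 3.4 to a suitable finite cover of each component of $W$. The boundary of the cover represents zero in $H_k(E;\mathbf Q)$, and therefore in $H_k(M;\mathbf Q)$. It also represents a nonzero multiple of the class of the boundary of that component. Summing over the components gives $z=0$.

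*Equality of images.* The group $H_k(\mathcal B;\mathbf Q)$ is generated by maps $W\to\mathcal B$ from closed connected oriented manifolds. After passing to a finite cover, Corollary 3.4 gives a class in $H_k(E;\mathbf Q)$ which projects to $[W]$. Its image in $H_k(M;\mathbf Q)$ maps to the same element of $H_k(\Gamma;\mathbf Q)$ as $[W]$ does. The opposite inclusion of images holds because $M\to B\Gamma$ factors through $\mathcal B$.

This proves Theorems 1.1 and 1.2.

For Theorem 1.3, take $\Gamma=G$ and let $W$ be a suitable finite cover of $B$. Choose a class in $H_*(E;\mathbf Q)$ projecting to $[W]$. By Thom's theorem, a nonzero multiple of it is represented by a closed oriented manifold $B'\to E$. The composite $B'\to B$ has nonzero degree. A map to $E$ is a map to $W$ together with an equivariant map from the induced cover to $T$, or to $T_a$ in the symplectic case. Pulling back the universal family gives the required family over $B'$. ∎

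**Remark 4.2.** Let $\Gamma\subset G(3)$. The theorems identify the kernel of $H^*(\Gamma;\mathbf Q)\to H^*(\mathcal B;\mathbf Q)$ with the kernel of restriction from $\mathcal D/\Gamma$ to the complement of the walls. So a characteristic class of the local system $H^2$ vanishes on all smooth, respectively symplectic, K3 bundles with monodromy in $\Gamma$ exactly when it can be supported on the walls.

### §4.3. Commuting automorphisms

We prove Theorem 1.4. As in the construction of geometric cycles in [MR] and [Ts], we intersect a wall with a flat subspace of the period domain.

Reverse the orientation if necessary, so that $\sigma<-8$ and $p=b^+$. The intersection form is indefinite and unimodular. By the classification of such forms, it has a characteristic element $c$ with $c^2=\sigma+8<0$.

Choose mutually orthogonal rational vectors $u_1,\dots,u_p\in c^\perp$ of positive square. Their orthogonal complement $N$ is negative definite, contains $c$, and has dimension $b^->p+8$.

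Next choose mutually orthogonal rational vectors $n_1,\dots,n_p\in N$ with
$$n_i^2=-2u_i^2,\qquad c\cdot n_i\ne0 .$$
This can be done inductively. At each step the remaining part of $N$ has dimension at least four. By the Hasse-Minkowski theorem it represents $-2u_i^2$, and the rational points of this affine quadric are Zariski dense. Choose $n_i$ neither orthogonal nor proportional to the projection of $c$ to the remaining part. That projection then stays nonzero for the next step.

On the plane spanned by $u_i$ and $n_i$, the form is a multiple of $x^2-2y^2$. The unit $3+2\sqrt2$ defines a hyperbolic rotation of this plane. Extend it by the identity on the orthogonal complement. Some power of it preserves $H^2(Y;\mathbf Z)$. These $p$ powers generate the group $A\cong\mathbf Z^p$.

Let $\hat u_i,\hat n_i$ be the normalizations of $u_i,n_i$, and define
$$\Phi(t)=\mathrm{span}\{\cosh t_i\,\hat u_i+\sinh t_i\,\hat n_i\}_{i=1}^p,\qquad t\in\mathbf R^p .$$
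This is a family of positive $p$-planes, on which $A$ acts as a lattice of translations. In the displayed orthonormal frame,
$$c^+=\big((c\cdot\hat n_i)\sinh t_i\big)_{i=1}^p .\tag{4.1}$$
So $|c^+|\to\infty$ as $t\to\infty$, and $c^+$ has relative Euler number $\pm1$ on every ball centred at the origin.

Suppose that a smooth $Y$-bundle over the $p$-torus has as its monodromy an injective homomorphism with image $A'\subset A$. Identify the torus with $\mathbf R^p/A'$, choose a fibrewise metric, and lift to $\mathbf R^p$. The period map $\Pi$ is equivariantly homotopic to $\Phi$.

The action of $A'$ is cocompact. Hence, throughout the homotopy, the positive definite forms $2|v^+|^2-v\cdot v$ are uniformly comparable to those of $\Phi(t)$. It follows that $|c^+|\to\infty$ uniformly along the homotopy. On a sufficiently large ball $Q$, the section $c^+$ of $H^+$ therefore still has relative Euler number $\pm1$.

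On the other hand, apply (2.2) over the compact torus, with $\mu=0$. For large $Q$ it shows that there are no solutions over $\partial Q$ for the Spin$^c$ structure with $c_1(L)=c$. This structure extends over $Q$ because $Q$ is contractible. By Lemma 2.2 the relative Euler number is zero. This contradiction proves Theorem 1.4. ∎
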